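\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{palatino}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem~\ref{thm:main}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{{\bf Parity Decision Trees for Fourier-Sparse Functions\\ with Disjoint Supports}}
\author{Claude}
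\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p,q:\F_2^n\to\R$ be functions with disjoint supports, each having at most $k$ nonzero Fourier coefficients. We prove that there is a parity decision tree of depth $2^{O(\sqrt{\log k\cdot\log\log k})}$ on every leaf of which one of the two functions vanishes identically. In particular, every $k$-Fourier-sparse Boolean function is computed by a parity decision tree of this depth. This improves on the $O(\sqrt k)$ bound of Tsang, Wong, Xie, and Zhang (FOCS,~2013).

As an application, the deterministic communication complexity of every XOR function of rank $k$ is $2^{O(\sqrt{\log k\cdot\log\log k})}$, where the log-rank conjecture predicts a polylogarithmic bound. Our depth bound also holds for Boolean functions that are merely quotients of two $k$-Fourier-sparse functions.
\end{abstract}

\section{Introduction}

Write a function $f:\F_2^n\to\R$ in the Fourier basis as
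\[
f=\sum_{\alpha\in\F_2^n}\hat f(\alpha)\cdot\chi_\alpha,\qquad\text{where }\chi_\alpha(x)=(-1)^{\langle\alpha,x\rangle},
\]
and call it \emph{$k$-Fourier-sparse} if at most $k$ terms are nonzero. Being both sparse and Boolean is a strong constraint. It forces the Fourier coefficients to be granular~\cite{GOSSW}, and it underlies the results of Gur and Tamuz~\cite{GT} and of Haviv and Regev~\cite{HR} on testing, list-decoding, and learning these functions. Behind these results lies a more basic question: what do Fourier-sparse Boolean functions look like?

The natural examples come from \emph{parity decision trees}, which adaptively query linear forms $\langle\alpha,x\rangle$ of the input. A function computed by such a tree of depth $D$ is $4^D$-Fourier-sparse. It is conjectured that, conversely, every $k$-Fourier-sparse Boolean function has a parity decision tree of depth polylogarithmic in $k$~\cite{MO,ZS,TWXZ}. This is closely related to the log-rank conjecture of Lov\'asz and Saks~\cite{LS}, which asserts that the deterministic communication complexity of a Boolean matrix is polylogarithmic in its real rank. Indeed, the rank of the \emph{XOR function} $F(x,y)=f(x+y)$ equals the Fourier-sparsity of $f$, and Hatami, Hosseini, and Lovett~\cite{HHL} proved that the communication complexity of $F$ is polynomially related to the parity decision tree depth of $f$.

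For general matrices of rank $k$, Lovett~\cite{Lovett} proved an upper bound of $O(\sqrt k\log k)$ on the communication complexity, which Sudakov and Tomon~\cite{ST} improved to $O(\sqrt k)$. For parity decision trees, the best published bound in terms of the sparsity alone is also $O(\sqrt k)$. It follows from the work of Tsang, Wong, Xie, and Zhang~\cite{TWXZ}, and another proof was given by Mande and Sanyal~\cite{MS}. More is known for functions of small $\F_2$-degree $d$, for which Zhang~\cite{Zhang} recently obtained depth $O(4^d\log k)$. In the other direction, depth $\Omega((\log k)^{\log_3 6})$ is sometimes necessary~\cite{OSTWZ}, and Hatami, Hosseini, Lovett, and Ostuni~\cite{HHLO} refuted two conjectures on the additive structure of the Fourier spectrum that had been proposed as routes to better upper bounds.

\subsection{Our Results}

\paragraph{Disjoint supports.}
A function $f$ takes values in $\{0,1\}$ exactly when $f$ and $1-f$ have disjoint supports. Our main theorem uses nothing else. It makes no assumption on the values of the functions or on the magnitudes of their Fourier coefficients.

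\begin{theorem}\label{thm:main}
Let $k\ge4$, and let $p,q:\F_2^n\to\R$ be $k$-Fourier-sparse functions such that $p(x)q(x)=0$ for all $x$. Then there is a parity decision tree of depth $2^{O(\sqrt{\log k\cdot\log\log k})}$ such that for every leaf, one of $p$ and $q$ vanishes on all the inputs that reach it.
\end{theorem}

Taking $p=f$ and $q=1-f$ gives the following.

\begin{corollary}\label{cor:Boolean}
Every $k$-Fourier-sparse function $f:\F_2^n\to\{0,1\}$ is computed by a parity decision tree of depth $2^{O(\sqrt{\log k\cdot\log\log k})}$.
\end{corollary}

We note that the field of coefficients matters. Over $\F_3$, the functions $p=\sum_i(-1)^{x_i}$ and $q=1-p^2$ have $O(n^2)$ terms and disjoint supports. A tree as in Theorem~\ref{thm:main} would test the Hamming weight of $x$ modulo $3$, which requires depth $\Omega(n)$.

\paragraph{The log-rank conjecture for XOR functions.}
Two players holding $x$ and $y$ can answer a parity query about $x+y$ by exchanging two bits. Hence Corollary~\ref{cor:Boolean} implies the following.

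\begin{corollary}\label{cor:XOR}
Every Boolean XOR function whose matrix has real rank at most $k$ has deterministic communication complexity $2^{O(\sqrt{\log k\cdot\log\log k})}$.
\end{corollary}

\noindent
This is smaller than every fixed power of $k$. It falls short of the conjectured polylogarithmic bound, which remains open.

\paragraph{Rational representations.}
Kothari, Kovacs-Deak, Wang, and Yang~\cite{KKWY} recently proved that a Boolean function that is a quotient of two low-degree polynomials has low degree itself, and hence a shallow decision tree. Theorem~\ref{thm:main} yields an analogue in which the degree is replaced by the number of monomials.

\begin{corollary}\label{cor:rational}
Suppose that $f:\F_2^n\to\{0,1\}$ satisfies $f=f_1/f_2$, where $f_1,f_2:\F_2^n\to\R$ are $k$-Fourier-sparse and $f_2$ is nowhere zero. Then $f$ is computed by a parity decision tree of depth $2^{O(\sqrt{\log k\cdot\log\log k})}$.
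\end{corollary}

\subsection{Overview of Proofs}

Let $A$ and $B$ be the Fourier spectra of $p$ and $q$, and let $C=A+B$. Querying a basis of a subspace $W$ identifies, or \emph{folds}, frequencies that agree modulo $W$. As in~\cite{TWXZ,MS}, our tree makes progress by folding, but we measure the progress on the iterated sumsets $rC=C+\cdots+C$. Put $s\approx\sqrt{\log k\cdot\log\log k}$, and call $C$ \emph{stable} if no subspace of dimension $2^{O(s)}$ folds a $2^{-O(s)}$ fraction of $rC$ for any $r\le2^{O(s)}$. The main task is to show that if $C$ is stable then $pq\neq0$.

The example to keep in mind is that of two homogeneous polynomials of degree about $s$, whose monomials are spread over many more than $2^s$ variables. Two typical monomials share no variable, so $p$ and $q$ multiply almost as they would in a polynomial ring, where the product cannot vanish. Our proof finds such a polynomial ring inside an arbitrary stable pair of spectra.

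\subsubsection{A Sum All of Whose Decompositions Are Good}

We fix a single element $z\in tC$ and study the ways to write it as a sum of $t$ elements of $C$. In the example, $z$ is a set of variables, and the summands that can occur come from the monomials in these variables. Counting and Pl\"unnecke's inequality show that for a suitable $t$, a typical $z$ has few partial sums, and that only a small fraction of the summands in any decomposition can be folded. We then repeatedly subtract offending summands. In the sum that remains, the possible summands span a space of dimension only $2^{O(s)}t$, each has only $2^{O(s)}$ representations as $\alpha+\beta$, and almost none of the summands in a decomposition are folded.

It is essential that this holds for \emph{every} decomposition. The Fourier coefficients may have very different magnitudes, so the decompositions that carry most of the weight may be a tiny minority.

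\subsubsection{From Frequencies to Monomials}

Next, we sample a decomposition with probability proportional to the product of the squared Fourier coefficients, and condition on the sum of its first $\ell$ terms. For a suitable $\ell$, the two frequencies $\alpha\in A$ and $\beta\in B$ that form the first term are nearly independent. This step is an entropy increment argument of the kind used for random walks on groups~\cite{KV} and in correlation rounding~\cite{RT}. A dimension count then shows that, modulo a small subspace, all the possible values of $\alpha$ and $\beta$ lie in a direct sum of $\ell$ spaces and typically have $O(s)$ nonzero components. We regard these components as formal variables.

In this way $p$ and $q$ give rise to formal polynomials $P$ and $Q$ of degree $O(s)$, and the identity $pq=0$ forces $PQ$ to have very small coefficients. This contradicts Bombieri's inequality~\cite{BBEM}.

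\section{Preliminaries}

Logarithms are to base $2$, and $[m]=\{1,\ldots,m\}$. The \emph{spectrum} of $f:\F_2^n\to\R$ is $\supp(\hat f)$. The identity $pq=0$ is equivalent to
\begin{equation}\label{eq:zero}
\sum_{\alpha+\beta=c}\hat p(\alpha)\hat q(\beta)=0\qquad\text{for every }c\in\F_2^n.
\end{equation}

\subsection*{Sumsets}

For $S\subseteq\F_2^n$, let $rS$ be the set of sums of $r$ elements of $S$, with $0S=\{0\}$. Repetitions are allowed in all sums. For a subspace $W$, let $S/W$ be the set of cosets of $W$ that meet $S$, and let
\[
S_W=\{c\in S\mid c+w\in S\text{ for some nonzero }w\in W\}
\]
be the set of elements \emph{folded} by $W$. This set grows with $W$ and satisfies $|S_W|\le2(|S|-|S/W|)$. Moreover, $S'+S_W\subseteq(S'+S)_W$ for every set $S'$.

\begin{theorem}[Pl\"unnecke's Inequality; see~\cite{Petridis}]\label{thm:Plunnecke}
Let $Y,E$ be finite subsets of an abelian group, with $Y\neq\emptyset$. If $|Y+E|\le K|Y|$, then $|vE|\le K^v|Y|$ for every $v\ge1$.
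\end{theorem}

We also need the standard moment estimate that underlies Chang's lemma~\cite{Chang}.

\begin{claim}\label{claim:anti}
Let $E\subseteq\F_2^n$ be a nonempty disjoint union of linearly independent sets of size $D$, and let $j$ be even. The sum of $j$ independent uniform elements of $E$ attains each value with probability at most $(j/D)^{j/2}$.
\end{claim}

\begin{proof}
By Fourier inversion, the probability is at most $\E_x[\mu(x)^j]$, where $\mu=|E|^{-1}\sum_{c\in E}\chi_c$. The function $\mu$ is an average of functions each of which is distributed as the mean of $D$ independent uniform signs. The $j$th moment of such a mean is at most $(j/D)^{j/2}$, and the claim follows by convexity.
\end{proof}

\subsection*{Entropy}

We write $H$, $I$, and $\KL$ for entropy, mutual information, and relative entropy. We use the following standard inequalities, for distributions $\mu,\nu$ on a finite set:
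\begin{equation}\label{eq:KL}
\sum_\omega\Big(\sqrt{\mu(\omega)}-\sqrt{\nu(\omega)}\Big)^2\le\KL(\mu\|\nu),
\qquad\quad
1-\nu(\supp\mu)\le\KL(\mu\|\nu).
\end{equation}
A random sequence is \emph{exchangeable} if its distribution is invariant under permutations of its entries.

\subsection*{Bombieri's Inequality}

For a real polynomial $P=\sum_aP_a\xi^a$ in formal variables $\xi_i$, let $\|P\|^2=\sum_aP_a^2$ and $\|P\|_*^2=\sum_aa!\cdot P_a^2$, where $a!=\prod_ia_i!$.

\begin{theorem}[\cite{BBEM}]\label{thm:Bombieri}
Every two homogeneous polynomials $P,Q$ satisfy $\|PQ\|_*\ge\|P\|_*\cdot\|Q\|_*$.
\end{theorem}

\begin{corollary}\label{cor:Bombieri}
If $P$ and $Q$ are multilinear polynomials of degree at most $g\ge1$, then their product in the polynomial ring satisfies $\|PQ\|^2\ge2^{-6g}\cdot\|P\|^2\|Q\|^2$.
\end{corollary}

\begin{proof}
Introduce a new variable $\xi_0$, and multiply the monomials of $P$ and $Q$ by powers of $\xi_0/\sqrt g$ to obtain homogeneous polynomials $\tilde P,\tilde Q$ of degree $g$. For $i\le g$ we have $i!/g^i\ge e^{-g}$, so $\|\tilde P\|_*^2\ge e^{-g}\|P\|^2$, and likewise for $Q$. For $i\le2g$ we have $i!/g^i\le4^g$, and every monomial $\xi^a$ of $PQ$ has $a!\le2^g$, so $\|\tilde P\tilde Q\|_*^2\le8^g\|PQ\|^2$. Apply Theorem~\ref{thm:Bombieri} and use $e^2<8$.
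\end{proof}

\section{Folding the Sumsets of the Spectra}

Throughout this section, $k\ge2^8$ and $p,q:\F_2^n\to\R$ are nonzero $k$-Fourier-sparse functions with spectra $A$ and $B$. We put $C=A+B$ and
\[
\kappa=\lceil2\log k\rceil,\qquad
s=\big\lceil\sqrt{\kappa\log\kappa}\,\big\rceil,\qquad
\eps=2^{-5000s},\qquad
T=\eps^{-40}\cdot(128\kappa)^{\lceil\kappa/s\rceil}.
\]
Note that $|C|\le|A||B|\le2^\kappa$, that $s\ge8$ and $\kappa\le\min(s^2,2^s)$, and that $T=2^{O(s)}$. No attempt is made to optimize the constants. We say that $C$ is \emph{stable} if
\[
|rC/W|>(1-\eps^2)\cdot|rC|
\]
for every $1\le r\le T$ and every subspace $W$ of dimension at most $2^{5s}T$. Our goal is the following.

\begin{theorem}\label{thm:stable}
If $C$ is stable, then $pq$ is not identically zero.
\end{theorem}

It will be convenient to keep track of the number of summands. A \emph{sum} is an element $y\in rC$ together with the integer $r\ge0$, which is called its \emph{length} and is denoted by $|y|$. The elements of $C$ are viewed as sums of length $1$, and lengths add when sums are added. We call $y$ a \emph{subsum} of $z$, and write $y\preceq z$, if $z=y+y'$ for some sum $y'$. In this case $y'$, which has length $|z|-|y|$, is denoted by $z-y$. The relation $\preceq$ is transitive. Finally, let
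\[
V(z)=\spn\{\alpha,\beta\mid\alpha\in A,\ \beta\in B,\ \alpha+\beta\preceq z\},
\]
and observe that $y\preceq z$ implies $V(y)\subseteq V(z)$.

\subsection{A Sum All of Whose Decompositions Are Good}

Assume from now on that $C$ is stable. The function $\sigma(r)=\log|rC|$ is nondecreasing and subadditive, with $0\le\sigma(r)\le\kappa r$. We first find a range in which it is close to linear.

\begin{claim}\label{claim:scale}
There are a positive multiple $j$ of $\eps^{-40}$ and a multiple $t\le T$ of $j$ such that $64\kappa j<t\le128\kappa j$ and, for $h=\sigma(j)/j$,
\[
\sigma(t)\ge t(h-2s)\qquad\text{and}\qquad\sigma(j)+\sigma(t-j)-\sigma(t)\le2sj.
\]
\end{claim}

\begin{proof}
Let $R=128\kappa$ and $t_i=\eps^{-40}R^i$ for $0\le i\le\lceil\kappa/s\rceil$. The ratios $\sigma(t_i)/t_i$ lie in $[0,\kappa]$, so at some step the ratio drops by at most $s$. This gives $j=t_i$ with $Rj\le T$ and $\sigma(Rj)\ge Rj(h-s)$. The numbers
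\[
\Delta_l=\sigma(j)+\sigma((l-1)j)-\sigma(lj),\qquad l\in[R],
\]
are nonnegative and add up to at most $Rjs$. Hence $\Delta_l\le2sj$ for some $l>R/2$. Take $t=lj$. Then $\sigma(t)=th-(\Delta_1+\cdots+\Delta_l)\ge th-Rjs\ge t(h-2s)$.
\end{proof}

Fix such $j$, $t$, and $h$, and define the integers
\[
d=2^{5s}t,\qquad M=2^{2s+2},\qquad N=\eps j/4.
\]
The next lemma is the only place where stability is used.

\begin{lemma}\label{lemma:generic}
There is a sum $z$ of length $t$ with the following properties.
\begin{enumerate}
\item[(a)] It has at most $2^{2sj+2}$ subsums of length $j$.
\item[(b)] Let $y_1,\ldots,y_R$ be at most $1/\eps$ sums of total length at most $j$, each with $\dim V(y_i)\le d$, and let $E=\bigcup_iC_{V(y_i)}$. Then no sum of $t/8$ elements of $E$ is a subsum of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $z$ uniformly from $tC$. The expected number of its subsums of length $j$ is $|jC|\cdot|(t-j)C|/|tC|\le2^{2sj}$, so (a) fails with probability at most $1/4$.

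For (b), choose $0\le r<j$ with $\sigma(r+1)-\sigma(r)\le h$, and let $Y=rC$. Then $|Y|\le2^{jh}$. For every subspace $W$ of dimension at most $d$, stability gives
\[
|Y+C_W|\le|(Y+C)_W|\le2\eps^2\cdot|Y+C|\le2\eps^2\cdot2^h|Y|.
\]
Thus a fixed set $E$ as in (b) satisfies $|Y+E|\le2\eps\cdot2^h|Y|$. Put $v=t/8$. Theorem~\ref{thm:Plunnecke} yields $|vE|\le(2\eps)^v2^{(v+j)h}$, and subadditivity yields $\sigma(t-v)\le(t-v+j)h$. Therefore
\[
\Pr\big[z\in vE+(t-v)C\big]\le\frac{(2\eps)^v\cdot2^{(t+2j)h}}{2^{t(h-2s)}}\le(2\eps)^v\cdot2^{2\kappa j+2st}.
\]
Sums of length zero contribute nothing to $E$. So $E$ is specified by a list of at most $j$ elements of $C$ and a division of this list into intervals, and there are at most $(2|C|)^{j+1}\le2^{2\kappa j}$ possibilities. By the union bound, (b) fails with probability at most $(2\eps)^{t/8}\cdot2^{3st}<1/2$.
\end{proof}

We now pass to a subsum of $z$ with much stronger properties.

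\begin{proposition}\label{prop:clean}
There is a sum $z_*$ of length $m\ge t/2$ with the following properties.
\begin{enumerate}
\item[(i)] $\dim V(z_*)\le d$.
\item[(ii)] Every $c\in C$ with $c\preceq z_*$ has fewer than $M$ representations as $\alpha+\beta$ with $\alpha\in A$, $\beta\in B$.
\item[(iii)] Let $y$ be any sum with $|y|\le4N$ and $\dim V(y)\le d$. Whenever $z_*=c_1+\cdots+c_m$ with $c_i\in C$, fewer than $\eps t$ of the indices $i$ satisfy $c_i\in C_{V(y)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the sum $z$ of Lemma~\ref{lemma:generic}. Each of the three properties is inherited by subsums, so we may obtain them one after the other.

\medskip\noindent\emph{Property (i).}
We maintain a subsum $z'\preceq z$ and a subspace $L$, initially $z$ and $\{0\}$. Let $E=\{c\in C\setminus L\mid c\preceq z'\}$ and $D=2^{4s+6}j$. While $E$ is nonempty, we perform one of the following steps.
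\begin{itemize}
\item If a subspace of dimension less than $D$ contains at least a quarter of $E$, add it to $L$.
\item If some $y\preceq z'$ with $|y|<j$ is such that at most $3|E|/4$ elements of $E$ are subsums of $z'-y$, replace $z'$ by $z'-y$.
\end{itemize}
Suppose that neither step applies. Extract disjoint linearly independent sets of size $D$ from $E$ for as long as possible, and let $E_0$ be their union. What is left spans a space of dimension less than $D$, so $|E_0|>3|E|/4$. Consequently, for every $y\preceq z'$ with $|y|<j$, more than half of the elements $c\in E_0$ satisfy $y+c\preceq z'$. It follows that the sum of $j$ independent uniform elements of $E_0$ is a subsum of $z'$ with probability at least $2^{-j}$. By Claim~\ref{claim:anti}, there are at least $2^{-j}(D/j)^{j/2}=2^{(2s+2)j}$ subsums of length $j$, contradicting Lemma~\ref{lemma:generic}(a).

Each step removes at least a quarter of $E$, so $E$ is empty after at most $3\kappa$ steps. Now choose $\alpha_0\in A$ and $\beta_0\in B$ with $\alpha_0+\beta_0\preceq z'$, and let $z_1=z'-(\alpha_0+\beta_0)$. If $\alpha\in A$ and $\beta\in B$ satisfy $\alpha+\beta\preceq z_1$, then $\alpha+\beta_0$ and $\alpha_0+\beta$ are subsums of $z'$ and thus belong to $L$. Hence $\dim V(z_1)\le3\kappa D+2\le d$. The length has decreased by at most $3\kappa j+1<t/16$.

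\medskip\noindent\emph{Property (ii).}
Subtract from $z_1$ elements of $C$ that have at least $M$ representations, one at a time, for as long as one of them is a subsum of what remains. We claim that fewer than $t/8+j$ elements are subtracted. Otherwise, let $c_1,\ldots,c_{t/8+j}$ be the first ones, and let $F_i=\{\alpha\in A\mid\alpha+c_i\in B\}$. Select indices greedily as follows. Let $y$ be the sum of the $c_i$ selected so far, and select a new index $i$ if the elements of $F_i$ are distinct modulo $V(y)$.

Suppose first that $j$ indices get selected, say $1,\ldots,j$ in this order. Then the vectors $\alpha_1+\cdots+\alpha_j$ with $\alpha_i\in F_i$ are all distinct. Indeed, if two choices had the same sum and $i$ were the last index at which they differ, two elements of $F_i$ would agree modulo $V(c_1+\cdots+c_{i-1})$. Fix a representation $c_i=\alpha_i+\beta_i$ for each $j<i\le2j$. For every choice of $\alpha_1,\ldots,\alpha_j$, regrouping the terms of $c_1+\cdots+c_{2j}$ shows that $\sum_{i\le j}(\alpha_i+\beta_{j+i})$ is a subsum of $z$ of length $j$. This gives at least $M^j$ such subsums, contradicting Lemma~\ref{lemma:generic}(a).

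Hence the selection stops with $|y|<j$. For each of the more than $t/8$ remaining indices $i$, two elements of $F_i$ agree modulo $V(y)$, so $c_i\in A_{V(y)}+B\subseteq C_{V(y)}$. Since $y\preceq z_1$, we have $\dim V(y)\le d$, and this contradicts Lemma~\ref{lemma:generic}(b).

\medskip\noindent\emph{Property (iii).}
As long as (iii) fails for the current sum, take a sum $y$ that witnesses the failure and subtract $\eps t$ summands that lie in $C_{V(y)}$. If this could be done $1/(8\eps)$ times, the witnesses would have total length at most $4N/(8\eps)\le j$, and the $t/8$ subtracted elements would contradict Lemma~\ref{lemma:generic}(b). So fewer than $t/8$ elements are subtracted.

\medskip
Altogether, the length has decreased by less than $t/16+(t/8+j)+t/8<t/2$.
\end{proof}

\subsection{Exchangeable Decompositions}

Fix $z_*$ and $m$ as in Proposition~\ref{prop:clean}. In this subsection, $c_1,\ldots,c_m\in C$ is an arbitrary exchangeable random sequence whose sum is always $z_*$, and $\ell$ is an arbitrary integer with
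\begin{equation}\label{eq:ell}
\eps^{-3}<\ell\le\eps^{-6}.
\end{equation}
Since $j\ge\eps^{-40}$ and $d\le2^{7s}j$, we have
\begin{equation}\label{eq:sizes}
\ell^2\le N,\qquad 4N\le t/4,\qquad\frac{10\,\ell^6d}{N^2}\le160\cdot2^{7s}\eps^2<\frac1{10}.
\end{equation}
For $I\subseteq[m]$ we write $V(I)=V(\sum_{i\in I}c_i)$. These spaces grow with $I$, and all of them lie in $V(z_*)$, which has dimension at most $d$. The following lemma shows that this alone produces a direct sum.

\begin{lemma}\label{lemma:direct}
There is a fixed set $J\subseteq[m]\setminus[\ell]$ of size at most $3N$ such that, with probability at least $0.9$, there are subspaces $U_i\subseteq V(J\cup\{i\})$, $i\in[\ell]$, satisfying the following.
\begin{enumerate}
\item[(a)] $V(I)\subseteq\sum_{i\in I}U_i$ for every $I\subseteq[\ell]$ of size at least $\ell-1$.
\item[(b)] If $u_i\in U_i$ and $u_1+\cdots+u_\ell\in V(J)$, then $u_i\in V(J)$ for every $i$.
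\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\{\ell+1,\ldots,\ell+N\}$ and $U_i=V(K\cup\{i\})$, and put $R=\lfloor N/\ell^2\rfloor$.

We start with (a). Let $I_1,I'_1\subseteq[\ell]$ and $K_0,K_1\subseteq K$ be pairwise disjoint, with $I_1,I_1'$ nonempty and $|K_1|=R\ell$. We claim that, except with probability $d/R^2$,
\begin{equation}\label{eq:split}
V(K_0\cup I_1\cup I'_1)\subseteq V(K_0\cup K_1\cup I_1)+V(K_0\cup K_1\cup I'_1).
\end{equation}
To see this, choose pairwise disjoint subsets $I_2,\ldots,I_R,I'_2,\ldots,I'_R$ of $K_1$ with $|I_a|=|I_1|$ and $|I'_b|=|I'_1|$, and consider the $R^2$ spaces $V_{ab}=V(K_0\cup I_a\cup I'_b)$. Call $(a,b)$ exceptional if $V_{ab}$ is not contained in the sum of the other spaces. Vectors witnessing different exceptional pairs are linearly independent, so there are at most $d$ such pairs. By exchangeability, $(1,1)$ is exceptional with probability at most $d/R^2$. Every $V_{ab}$ other than $V_{11}$ is contained in the right-hand side of~\eqref{eq:split}, and the claim follows.

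Given $I\subseteq[\ell]$, apply~\eqref{eq:split} $|I|-1$ times to split off the elements of $I$ one by one. At each step, $K_1$ is a fresh subset of $K$, and $K_0$ is the union of the subsets used before. This gives $V(I)\subseteq\sum_{i\in I}U_i$. The $\ell+1$ sets in (a) require at most $2\ell^2$ applications, so (a) fails with probability at most $2\ell^2d/R^2\le8\ell^6d/N^2$.

For (b), let $J_r=\{\ell+1,\ldots,\ell+N+r\}$ for $0\le r\le2N$, and let $\gamma(r)$ be the expected dimension of the image of $U_1$ modulo $V(J_r)$. The function $\gamma$ is nonincreasing, and by exchangeability, for $r<2N$,
\[
\gamma(r)\le\E\big[\dim V(J_r\cup\{1\})-\dim V(J_r)\big]=\E\big[\dim V(J_{r+1})-\dim V(J_r)\big].
\]
Summing over $r<N$ gives $\gamma(N)\le d/N$. Hence some $r\in[N,2N-\ell]$ satisfies $\gamma(r)-\gamma(r+\ell)\le2\ell d/N^2$. Take $J=J_r$.

For $i\in[\ell]$, let $W_i=V(J\cup([\ell]\setminus\{i\}))$. By exchangeability, the nonnegative integer $\dim(U_i\cap W_i)-\dim(U_i\cap V(J))$ has expectation $\gamma(r)-\gamma(r+\ell-1)$. So, except with probability $2\ell^2d/N^2$, we have $U_i\cap W_i\subseteq V(J)$ for all $i$. This implies (b), because $W_i$ contains $V(J)$ and every $U_{i'}$ with $i'\ne i$. By~\eqref{eq:sizes}, the total failure probability is less than $1/10$.
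\end{proof}

Fix the set $J$ of Lemma~\ref{lemma:direct}, and let $y=\sum_{i\in J}c_i$. We will need to enlarge $V(J)$ by a few summands that are chosen adaptively, so we bound the folding for all such enlargements at once. Put $b=10s/\eps$, and note that $b\le N$. Call the sequence $(c_1,\ldots,c_m)$ \emph{unfolded} if for every sum $y'$ with $|y'|\le b$ and $\dim V(y+y')\le d$, fewer than $22\eps\ell$ of the indices $i\in[\ell]$ satisfy $c_i\in C_{V(y+y')}$.

\begin{lemma}\label{lemma:unfolded}
The sequence is unfolded with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Condition on $(c_i)_{i\in J}$ and on the multiset of the other entries. There are at least $t/4$ other entries, and they appear in a uniformly random order. Fix $y'$. By Proposition~\ref{prop:clean}(iii), at most a $4\eps$ fraction of them lie in $C_{V(y+y')}$. For $v=\lceil22\eps\ell\rceil$, the probability that at least $v$ of the first $\ell$ entries do so is at most $\binom\ell v(4\eps)^v\le(4e\eps\ell/v)^v\le2^{-v}$. There are at most $2^{\kappa(b+1)}$ choices of $y'$. The lemma follows by the union bound, since $\kappa(b+1)\le\eps^{-2}$ and $v\ge22\eps^{-2}$.
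\end{proof}

\subsection{From Frequencies to Monomials}

So far we have used only the spectra. We now bring in the Fourier coefficients. For a distribution $\pi$ on $A\times B$, let $\pi_A$ and $\pi_B$ denote its marginals.

\begin{proposition}\label{prop:model}
There are a distribution $\pi$ on $A\times B$, a subspace $W\subseteq\F_2^n$, and a direct sum $\bigoplus_i\bar U_i$ of subspaces of $\F_2^n/W$ with the following properties.
\begin{enumerate}
\item\label{itm:form} $\pi(\alpha,\beta)=\hat p(\alpha)^2\hat q(\beta)^2\psi(\alpha+\beta)^2$ for some function $\psi\ge0$ on $C$, and every $c$ with $\psi(c)\neq0$ has fewer than $M$ representations in $A+B$.
\item\label{itm:product} $\KL(\pi\|\pi_A\times\pi_B)\le\eps$.
\item\label{itm:fold} $\Pr_\pi[\alpha+\beta\in C_W]\le32\eps$.
\item\label{itm:sparse} The image modulo $W$ of every $\alpha\in\supp\pi_A$ and every $\beta\in\supp\pi_B$ lies in $\bigoplus_i\bar U_i$. Denote the components by $\alpha^{(i)}$ and $\beta^{(i)}$. There are numbers $0\le a_i\le\eps$ with $\sum_ia_i\le10s$ such that
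\[
\Pr_{\pi_A}[\alpha^{(i)}\neq0]\le a_i\qquad\text{and}\qquad\Pr_{\pi_B}[\beta^{(i)}\neq0]\le a_i.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a sequence $X=(X_1,\ldots,X_m)$ of pairs $X_i=(\alpha_i,\beta_i)\in A\times B$, subject to $\sum_i(\alpha_i+\beta_i)=z_*$, with probability proportional to the weight $\prod_i\hat p(\alpha_i)^2\hat q(\beta_i)^2$. This distribution is invariant under permuting the $\alpha_i$'s and, separately, the $\beta_i$'s. In particular, the sequence $c_i=\alpha_i+\beta_i$ is exchangeable. Let $u_r=c_1+\cdots+c_r$. The distribution of $X_1,\ldots,X_r$ given the other pairs depends only on $u_r$.

We first choose $\ell$. Let $\eta(r)=H(X_1\mid u_r)\in[0,\kappa]$. For $r\ge2$, the last observation gives $H(X_1\mid u_r,X_r)=\eta(r-1)$, and therefore
\[
\eta(r)-\eta(r-1)=I(X_1;X_r\mid u_r).
\]
The sum of $s/r$ over $\eps^{-3}<r\le\eps^{-6}$ exceeds $s^2\ge\kappa$. So there is an $\ell$ satisfying~\eqref{eq:ell} such that, for $u=u_\ell$,
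\begin{equation}\label{eq:info}
I(X_1;X_2\mid u)=I(X_1;X_\ell\mid u)\le s/\ell.
\end{equation}

Let $\pi$ be the distribution of $X_1$ given $u$. It is a function of $u$, and it always satisfies Item~\ref{itm:form}. Indeed, we may take $\psi(c)^2=Z_{\ell-1}(u+c)/Z_\ell(u)$, where $Z_r(w)$ is the total weight of the sequences of $r$ pairs that add up to the vector $w$. If $\psi(c)\neq0$ then $c\preceq u\preceq z_*$, so Proposition~\ref{prop:clean}(ii) applies. For $i\in[\ell]$, define
\[
a_i=\Pr_{(\alpha,\beta)\sim\pi}\big[\alpha+\beta\not\preceq u-c_i\big].
\]
Finally, let $X'$ be obtained from $X$ by resampling the first $\ell$ pairs given $u$. Then $X'$ has the same distribution as $X$, and given $X$, each of $X'_1,\ldots,X'_\ell$ has distribution $\pi$.

We claim that each of the following four conditions on $X$ holds with probability at least $0.9$.
\begin{itemize}
\item \emph{$\KL(\pi\|\pi_A\times\pi_B)\le10s/\ell$.} Given $u$, the pair $(\alpha_1,\beta_2)$ has distribution $\pi$, so the expectation of the left-hand side is $I(\alpha_1;\beta_2\mid u)\le s/\ell$ by~\eqref{eq:info}. Apply Markov's inequality.
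\item \emph{$\sum_{i\in[\ell]}a_i\le10s$.} We always have $c_1+c_2\preceq u$, while $\E[a_i\mid u]$ is the probability that this relation fails for two independent samples from $\pi$. By~\eqref{eq:KL} and~\eqref{eq:info}, $\E[a_i]\le s/\ell$. Apply Markov's inequality.
\item \emph{Given $X$, the sequence of sums of the pairs of $X'$ is unfolded with probability at least $1-10\eps$.} This follows from Lemma~\ref{lemma:unfolded} and Markov's inequality.
\item \emph{There are subspaces $U_i$ as in Lemma~\ref{lemma:direct}.}
\end{itemize}
Fix an $X$ that satisfies all four conditions. Item~\ref{itm:product} follows from the first one.

Let $I_0=\{i\in[\ell]\mid a_i>\eps\}$, so that $|I_0|\le b$, and let
\[
W=V(J)+\sum_{i\in I_0}U_i.
\]
Then $W\subseteq V(J\cup I_0)=V(y+y')$ for $y'=\sum_{i\in I_0}c_i$, and the latter space has dimension at most $d$. The sequences $X$ and $X'$ agree on $J$. By the third condition, the expected fraction of the first $\ell$ pairs of $X'$ whose sum lies in $C_W$ is at most $22\eps+10\eps$. This proves Item~\ref{itm:fold}.

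For $i\in[\ell]\setminus I_0$, let $\bar U_i=(U_i+W)/W$. These spaces form a direct sum by Lemma~\ref{lemma:direct}(b). Every $(\alpha,\beta)\in\supp\pi$ satisfies $\alpha,\beta\in V([\ell])$, so by Lemma~\ref{lemma:direct}(a) their images lie in this direct sum. If in addition $\alpha+\beta\preceq u-c_i$, then $\alpha,\beta\in V([\ell]\setminus\{i\})$, and Lemma~\ref{lemma:direct}(a) gives $\alpha^{(i)}=\beta^{(i)}=0$. This proves Item~\ref{itm:sparse}.
\end{proof}

We are now ready to apply Bombieri's inequality.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Suppose that $C$ is stable and that $pq=0$, and take the objects given by Proposition~\ref{prop:model}. Define
\[
F(\alpha)=\sign(\hat p(\alpha))\sqrt{\pi_A(\alpha)},\qquad
G(\beta)=\sign(\hat q(\beta))\sqrt{\pi_B(\beta)},\qquad
\Psi(\alpha,\beta)=\hat p(\alpha)\hat q(\beta)\psi(\alpha+\beta).
\]
Then $\Psi^2=\pi$. By~\eqref{eq:zero}, \eqref{eq:KL}, and Item~\ref{itm:product},
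\begin{equation}\label{eq:Psi}
\sum_{\alpha+\beta=c}\Psi(\alpha,\beta)=0\ \text{ for every }c,
\qquad\text{and}\qquad
\sum_{\alpha,\beta}\big(\Psi(\alpha,\beta)-F(\alpha)G(\beta)\big)^2\le\eps.
\end{equation}

Introduce a formal variable $\xi_{i,w}$ for every $i$ and every nonzero $w\in\bar U_i$. To a vector $v$ whose image modulo $W$ lies in $\bigoplus_i\bar U_i$, assign the multilinear monomial
\[
\phi(v)=\prod_{i:\ v^{(i)}\neq0}\xi_{i,v^{(i)}},
\]
and let $\deg v$ denote its degree. The monomial $\phi(v)$ determines $v$ modulo $W$. Hence $\phi$ is injective on $A_0=\supp\pi_A\setminus A_W$ and on $B_0=\supp\pi_B\setminus B_W$. Let $g=700s$, and define
\[
P=\sum_{\substack{\alpha\in A_0\\ \deg\alpha\le g}}F(\alpha)\cdot16^{-\deg\alpha}\cdot\phi(\alpha),
\qquad
Q=\sum_{\substack{\beta\in B_0\\ \deg\beta\le g}}G(\beta)\cdot16^{-\deg\beta}\cdot\phi(\beta).
\]
We derive contradictory bounds on $\|PQ\|$.

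\medskip\noindent\emph{Lower bound.}
Since $A_W+B\subseteq C_W$, Item~\ref{itm:fold} gives $\pi_A(A_0)\ge1-32\eps$. By Item~\ref{itm:sparse} and Markov's inequality, $\deg\alpha\le40s$ with probability at least $3/4$ under $\pi_A$. Thus $\|P\|^2\ge\frac12\cdot2^{-320s}$, and the same holds for $Q$. Corollary~\ref{cor:Bombieri} yields
\begin{equation}\label{eq:lower}
\|PQ\|^2\ge2^{-4840s-2}.
\end{equation}

\noindent\emph{Upper bound.}
For a function $\Theta$ on $A_0\times B_0$, let
\[
\calL(\Theta)=\sum_{(\alpha,\beta)\in A_0\times B_0}\Theta(\alpha,\beta)\cdot16^{-\deg\alpha-\deg\beta}\cdot\phi(\alpha)\phi(\beta).
\]
A monomial of degree $r$ is an ordered product of two monomials in at most $2^r$ ways. By the injectivity of $\phi$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:L}
\|\calL(\Theta)\|^2\le\sum_{(\alpha,\beta)\in A_0\times B_0}2^{-7(\deg\alpha+\deg\beta)}\cdot\Theta(\alpha,\beta)^2.
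\end{equation}

Say that $\alpha$ and $\beta$ \emph{collide} if $\alpha^{(i)}$ and $\beta^{(i)}$ are both nonzero for some $i$. Under $\pi_A\times\pi_B$ this has probability at most $\sum_ia_i^2\le10s\eps$. By~\eqref{eq:Psi} and the triangle inequality, under $\pi$ it has probability at most $(\sqrt{10s\eps}+\sqrt\eps)^2\le22s\eps$. Let $\calD$ be the set of pairs in $\supp\pi$ that do not collide and satisfy $\alpha+\beta\notin C_W$. Then $\calD\subseteq A_0\times B_0$, and
\[
\delta:=1-\pi(\calD)\le54s\eps.
\]
Let $\calG$ be the set of pairs in $A_0\times B_0$ in which both degrees are at most $g$. We have
\[
PQ=\calL\big((F\otimes G-\Psi)\cdot\one_\calG\big)+\calL\big(\Psi\cdot(\one_\calG-\one_\calD)\big)+\calL(\Psi\cdot\one_\calD).
\]
By~\eqref{eq:Psi} and~\eqref{eq:L}, the squared norm of the first term is at most $\eps$. That of the second is at most $\delta+2^{-7g}$, since $\pi(\calG\setminus\calD)\le\delta$ and every pair in $\calD\setminus\calG$ has total degree larger than $g$.

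For the third term, notice that $\phi(\alpha)\phi(\beta)=\phi(\alpha+\beta)$ for every $(\alpha,\beta)\in\calD$. The sums $c=\alpha+\beta$ that arise lie outside $C_W$, so distinct sums give distinct monomials. Using the first part of~\eqref{eq:Psi}, and then Item~\ref{itm:form} with the Cauchy--Schwarz inequality, we get
\[
\|\calL(\Psi\cdot\one_\calD)\|^2
\le\sum_c\Big(\sum_{\substack{\alpha+\beta=c\\(\alpha,\beta)\in\calD}}\Psi(\alpha,\beta)\Big)^2
=\sum_c\Big(\sum_{\substack{\alpha+\beta=c\\(\alpha,\beta)\notin\calD}}\Psi(\alpha,\beta)\Big)^2
\le M\delta.
\]
Each of $\eps$, $\delta$, $2^{-7g}$, and $M\delta$ is at most $2^{-4900s}$. Therefore
\[
\|PQ\|^2\le3\,(\eps+\delta+2^{-7g}+M\delta)\le12\cdot2^{-4900s},
\]
which contradicts~\eqref{eq:lower}.
\end{proof}

\section{Constructing the Parity Decision Tree}

With Theorem~\ref{thm:stable} in hand, we return to our main result.

\begin{thma}
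Let $k\ge4$, and let $p,q:\F_2^n\to\R$ be $k$-Fourier-sparse functions such that $p(x)q(x)=0$ for all $x$. Then there is a parity decision tree of depth $2^{O(\sqrt{\log k\cdot\log\log k})}$ such that for every leaf, one of $p$ and $q$ vanishes on all the inputs that reach it.
\end{thma}

\begin{proof}
We may assume that $k\ge2^8$. The parameters $\kappa,s,\eps,T$ depend only on $k$ and stay fixed during the construction. If $p$ or $q$ is identically zero, the tree stops. Otherwise, let $C=\supp(\hat p)+\supp(\hat q)$, and consider the potential
\[
\Phi(p,q)=\sum_{r=1}^T\log|rC|\in[0,\kappa T^2].
\]
By Theorem~\ref{thm:stable}, $C$ is not stable. So there are $r_0\le T$ and a subspace $W$ of dimension at most $2^{5s}T$ such that $|r_0C/W|\le(1-\eps^2)|r_0C|$. The tree queries a basis of $W$, which confines the input to a coset $x_0+W^\perp$.

Consider the functions $p'(x)=p(x_0+x)$ and $q'(x)=q(x_0+x)$ on $W^\perp$. The characters of $W^\perp$ are indexed by $\F_2^n/W$, and the spectra of $p'$ and $q'$ are contained in $\supp(\hat p)/W$ and $\supp(\hat q)/W$. Hence $p'$ and $q'$ are again $k$-Fourier-sparse with disjoint supports. If both are nonzero, then no term of the potential increases, and the term of $r_0$ decreases by at least $\eps^2$. The tree continues recursively with $p'$ and $q'$, as a parity query on $W^\perp$ can be answered by one parity query to the original input.

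Every branch stops after at most $\kappa T^2/\eps^2+1$ rounds. The depth is therefore at most
\[
\big(\kappa T^2/\eps^2+1\big)\cdot2^{5s}T=2^{O(s)}=2^{O(\sqrt{\log k\cdot\log\log k})}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:Boolean}, \ref{cor:XOR}, and~\ref{cor:rational}]
Let $f=f_1/f_2$ be as in Corollary~\ref{cor:rational}. The functions $p=f_1$ and $q=f_2-f_1$ are $2k$-Fourier-sparse, and their supports are $f^{-1}(1)$ and $f^{-1}(0)$. So $f$ is constant on every leaf of the tree given by Theorem~\ref{thm:main}. This proves Corollary~\ref{cor:rational}, and the case $f_2=1$ is Corollary~\ref{cor:Boolean}. Finally, the eigenvalues of the matrix $(f(x+y))_{x,y}$ are the numbers $2^n\hat f(\alpha)$, so its rank is the Fourier-sparsity of $f$. Simulating the tree of Corollary~\ref{cor:Boolean} on $x+y$, with two bits per query, proves Corollary~\ref{cor:XOR}.
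\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BBEM}
B.~Beauzamy, E.~Bombieri, P.~Enflo, and H.~L. Montgomery.
Products of polynomials in many variables.
\emph{J. Number Theory}, 36(2):219--245, 1990.

\bibitem{Chang}
M.-C. Chang.
A polynomial bound in Freiman's theorem.
\emph{Duke Math. J.}, 113(3):399--419, 2002.

\bibitem{GOSSW}
P.~Gopalan, R.~O'Donnell, R.~A. Servedio, A.~Shpilka, and K.~Wimmer.
Testing Fourier dimensionality and sparsity.
\emph{SIAM J. Comput.}, 40(4):1075--1100, 2011.

\bibitem{GT}
T.~Gur and O.~Tamuz.
Testing Booleanity and the uncertainty principle.
\emph{Chicago J. Theor. Comput. Sci.}, 2013.

\bibitem{HHL}
H.~Hatami, K.~Hosseini, and S.~Lovett.
Structure of protocols for XOR functions.
\emph{SIAM J. Comput.}, 47(1):208--217, 2018.

\bibitem{HHLO}
H.~Hatami, K.~Hosseini, S.~Lovett, and A.~Ostuni.
Refuting approaches to the log-rank conjecture for XOR functions.
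In \emph{ICALP}, 2024. arXiv:2312.09400.

\bibitem{HR}
I.~Haviv and O.~Regev.
The list-decoding size of Fourier-sparse Boolean functions.
In \emph{CCC}, 2015. arXiv:1504.01649.

\bibitem{KV}
V.~A. Kaimanovich and A.~M. Vershik.
Random walks on discrete groups: boundary and entropy.
\emph{Ann. Probab.}, 11(3):457--490, 1983.

\bibitem{KKWY}
R.~Kothari, M.~Kovacs-Deak, D.~Wang, and R.~Z. Yang.
Rational degree is polynomially related to degree.
arXiv:2601.08727, 2026.

\bibitem{LS}
L.~Lov\'asz and M.~Saks.
Lattices, M\"obius functions and communication complexity.
In \emph{FOCS}, 1988.

\bibitem{Lovett}
S.~Lovett.
Communication is bounded by root of rank.
\emph{J. ACM}, 63(1), 2016.

\bibitem{MS}
N.~S. Mande and S.~Sanyal.
On parity decision trees for Fourier-sparse Boolean functions.
In \emph{FSTTCS}, 2020. arXiv:2008.00266.

\bibitem{MO}
A.~Montanaro and T.~Osborne.
On the communication complexity of XOR functions.
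arXiv:0909.3392, 2009.

\bibitem{OSTWZ}
R.~O'Donnell, X.~Sun, L.-Y. Tan, J.~Wright, and Y.~Zhao.
A composition theorem for parity kill number.
In \emph{CCC}, 2014.

\bibitem{Petridis}
G.~Petridis.
New proofs of Pl\"unnecke-type estimates for product sets in groups.
\emph{Combinatorica}, 32(6):721--733, 2012.

\bibitem{RT}
P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies.
In \emph{SODA}, 2012.

\bibitem{ST}
B.~Sudakov and I.~Tomon.
Matrix discrepancy and the log-rank conjecture.
arXiv:2311.18524, 2023.

\bibitem{TWXZ}
H.~Y. Tsang, C.~H. Wong, N.~Xie, and S.~Zhang.
Fourier sparsity, spectral norm, and the log-rank conjecture.
In \emph{FOCS}, 2013.

\bibitem{Zhang}
S.~Zhang.
Parity decision trees of depth $O(4^d\log\|\hat f\|_1)$ for Boolean functions $f$ of $\F_2$-degree $d$.
arXiv:2611.03452, 2026.

\bibitem{ZS}
Z.~Zhang and Y.~Shi.
On the parity complexity measures of Boolean functions.
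\emph{Theor. Comput. Sci.}, 411:2612--2618, 2010.

\end{thebibliography}

\end{document}
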